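\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}


\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\Id}{{\rm Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}

\title[Moment measures and mean Lipschitz bounds]
{Moment measures and mean Lipschitz bounds for optimal transportation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be the optimal transportation of the standard Gaussian measure $\gamma$
onto a log-concave probability measure $\mu$ on $\R^n$ with Poincar\'e constant $C_P$.
We prove that $\int \Tr \exp\bigl(c\,(DT)^2/C_P\bigr)\, d\gamma \le 2n$ with a universal $c>0$.
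Together with the recent solution of the Kannan--Lov\'asz--Simonovits conjecture, this gives
$\int \|DT\|_{op}\, d\gamma \le C\sqrt{\log (en)}$ for every isotropic $\mu$.
For the solution $\Phi$ of the real K\"ahler--Einstein equation with an isotropic
log-concave moment measure we prove that
$\int \|D^2\Phi\|_{op}\, e^{-\Phi} dx \le e\log(en)$.
Both bounds have the optimal order.
The proofs are based on dissipation estimates for the information of matrix-valued densities
in the Hessian metric.
\end{abstract}

\maketitle

\section{Introduction}

Every probability measure $\mu = e^{-V}dx$ on $\R^n$ is the image of the standard Gaussian
measure $\gamma$ under the gradient of a convex function:
$$
T = \nabla \Phi, \quad \mu = \gamma \circ T^{-1}.
$$
The mapping $T$ is called the optimal transportation, or the Brenier map.
By the contraction theorem of Caffarelli \cite{Caf00}, it is $1$-Lipschitz if $D^2V \ge \Id$.
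When $V$ is only convex, i.e., $\mu$ is log-concave, $T$ need not be Lipschitz even for $n=1$.
A natural substitute for the Lipschitz constant is then the mean operator norm
\begin{equation}
\label{mean}
\int \|DT\|_{op}\, d\gamma .
\end{equation}
We determine how large (\ref{mean}) can be for a log-concave measure that is
isotropic, i.e., has zero mean and identity covariance.

The interest in (\ref{mean}) comes from a theorem of E.~Milman \cite{Mil}, by which
its square dominates, up to a universal factor, the Poincar\'e constant $C_P(\mu)$.
The problem of estimating it is discussed in the survey \cite{Kol11}.
Integral bounds for $\|DT\|_{op}$ were obtained in \cite{Kol13} for uniformly log-concave targets.
It was shown in \cite{KK} that the logarithm of each eigenvalue of $DT$ has variance at most $4$,
but this does not locate the eigenvalues.
Mikulincer and Shenfeld \cite{MS} proved a polylogarithmic bound for a different mapping,
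the Brownian transport map, which is defined on the Wiener space.
For the optimal transportation, the general bounds known to us are powers of $n$.
The Kannan--Lov\'asz--Simonovits (KLS) conjecture, which says that $C_P(\mu) \le C$ for isotropic
log-concave $\mu$, is now a theorem \cite{BKL}. This alone does not bound
(\ref{mean}), since Milman's inequality goes in the other direction.

There is a parallel problem for moment measures. A centered measure $\mu$ is the
moment measure of a convex function $\Phi$ if $\nabla\Phi$ takes $e^{-\Phi}dx$ to $\mu$
(see \cite{CK}). Thus $\Phi$ solves the real K\"ahler--Einstein equation
\begin{equation}
\label{KE}
e^{-V(\nabla\Phi)} \det D^2\Phi = e^{-\Phi}.
\end{equation}
The matrix $D^2\Phi$ provides a Stein kernel for $\mu$ (see \cite{Fa}).
For log-concave $\mu$, Klartag \cite{Kl14} estimated $\Delta\Phi$ in terms of the size of the support
and obtained moment bounds for a single second derivative.
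The second moment of the whole matrix was estimated in the works of Chen and Klartag \cite{ChK}
and Letwin \cite{Let} on the thin-shell and KLS problems.
For the mean operator norm their estimate gives the order $\sqrt{n}$.

Our main result is as follows (see Theorem \ref{main} and Corollary \ref{cor-gauss}).
Here and below $c$ and $C$ denote positive universal constants.

\begin{theorem}
\label{intro1}
Let $\mu = e^{-V}dx$ be a log-concave probability measure on $\R^n$ and let $T$ be the optimal
transportation of $\gamma$ onto $\mu$. Then
$$
\int \Tr \exp\Bigl( \frac{c\,(DT)^2}{C_P(\mu)} \Bigr) d\gamma \le 2n
$$
and
$$
c\sqrt{C_P(\mu)} \le \int \|DT\|_{op}\, d\gamma \le C \sqrt{C_P(\mu)\log(en)} .
$$
Consequently, the supremum of {\rm (\ref{mean})} over all isotropic log-concave measures on $\R^n$
is of order $\sqrt{\log (en)}$.
\end{theorem}

The lower bound is the inequality of Milman mentioned above.
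The KLS theorem is needed only for the last assertion.

A related argument appears in the work of Kolesnikov and Kosov \cite{KKos}.
They use the Poincar\'e constant to estimate the mean operator norm of the Hessian
of a transportation potential. The link is a stability property: under a Poincar\'e inequality,
information dissipates faster than curvature alone guarantees (see \cite{FIL}).
In \cite{KKos} this is applied to moment measures of finite Gaussian Fisher information,
and the bounds depend on that information, which for an isotropic log-concave measure is
often of order $n$ or infinite.
We prove a similar property for matrix-valued densities and for the diffusion of the
Hessian metric $D^2\Phi$. The twice differentiated Monge--Amp\`ere equation, which is used in
\cite{KKos} through the maximum principle, shows that averages of $D^2\Phi$ decrease along this
diffusion at most at unit speed. The Poincar\'e inequality shows that information decreases
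at least at a fixed speed until the density is nearly constant. We compare these two speeds.

We also solve the problem for equation (\ref{KE}), with an explicit constant and without
the KLS theorem (see Theorem \ref{main-KE} and Corollary \ref{cor-KE}).

\begin{theorem}
\label{intro2}
Let an isotropic log-concave measure on $\R^n$ be the moment measure of $\Phi$.
Then for all $p \ge 1$
$$
\int \Tr (D^2\Phi)^p\, e^{-\Phi}dx \le p^p\, n,
\qquad
\int \|D^2\Phi\|_{op}\, e^{-\Phi}dx \le e \log(en).
$$
\end{theorem}

For the product of exponential distributions these two integrals
are at least $(p/e)^p n$ and $\log n$, respectively.

\section{Matrix inequalities}

\subsection{Notation}

For diffusion semigroups and Bakry--\'Emery curvature we refer to \cite{BGL}.
All log-concave measures below are probability measures with densities.
The Poincar\'e constant $C_P = C_P(\mu)$ is the smallest number such that
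$\Var_\mu f \le C_P \int |\nabla f|^2 d\mu$ for all locally Lipschitz $f\in L^2(\mu)$.
We write $\|A\|$ for the Hilbert--Schmidt norm. If $A,B \ge 0$ are symmetric matrices,
the eigenvalues of $BA$ are non-negative, and the sum of their $p$-th powers is denoted by
$$
\Tr (BA)^p = \Tr \bigl[(B^{1/2}AB^{1/2})^p\bigr] = \Tr \bigl[(A^{1/2}BA^{1/2})^p\bigr].
$$

In this section $T = \nabla\Phi$ is the optimal transportation of a probability measure
$\nu = e^{-U}dx$ onto $\mu = e^{-V}dx$, and $H = D^2\Phi$. Thus
\begin{equation}
\label{MA}
\log\det H = V(\nabla\Phi) - U.
\end{equation}
We shall need two cases: $\nu = \gamma$ and $U = \Phi$.

\medskip
{\bf Assumption I.} The functions $U$ and $V$ are smooth and for some $\varepsilon>0$
$$
\varepsilon\, \Id \le D^2U \le \varepsilon^{-1}\Id, \quad
\varepsilon\, \Id \le D^2V \le \varepsilon^{-1}\Id .
$$

This assumption will be removed by approximation.
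The contraction theorem (\cite{Caf00}, \cite{Kol11}) states that the bounds
$D^2U \le a\, \Id$ and $D^2V \ge b\, \Id$ with $a,b>0$, understood in the sense of distributions,
imply $H \le \sqrt{a/b}\ \Id$. Applying it to $T$ and $T^{-1}$ we get
\begin{equation}
\label{twosided}
\varepsilon\, \Id \le H \le \varepsilon^{-1} \Id .
\end{equation}
By interior regularity \cite{Caf90} and the Schauder estimates, $T$ is a smooth diffeomorphism.

Consider the operator
$$
Lu = \Tr (H^{-1}D^2u) - \langle \nabla V(T), \nabla u\rangle
= e^{U} {\rm div}\bigl(e^{-U}H^{-1}\nabla u\bigr).
$$
The two expressions agree by (\ref{MA}), because the cofactor matrix of $H$ is divergence-free.
Hence $L$ is the weighted Laplacian of the Riemannian metric $H$ with the measure $\nu$.
By (\ref{twosided}), the form $\int \langle H^{-1}\nabla u,\nabla u\rangle d\nu$ is closed on
$W^{1,2}(\nu)$ and has a spectral gap. Let $P_t$ be its Markov semigroup.
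For $t>0$ the function $P_tu$ is a smooth solution of $\partial_t P_tu = LP_tu$.

Fix a smooth compactly supported function $0\le \chi\le 1$ equal to $1$ on the unit ball
and set $\chi_r(x) = \chi(x/r)$, $r \ge 1$. Since $\nabla V(T)$ grows at most linearly,
\begin{equation}
\label{cutoff}
\sup_{r\ge 1}\, \sup_x |L\chi_r(x)| < \infty, \qquad L\chi_r(x) = 0 \ \hbox{ for } |x|<r.
\end{equation}

Let $\mathcal{S}_m$ be the space of bounded functions on $\R^n$ whose values are
symmetric $m\times m$ matrices and whose entries belong to $W^{1,2}(\nu)$.
The operators $L$ and $P_t$ act entrywise, and $P_t$ preserves matrix inequalities.
For $F,G \in \mathcal{S}_m$ we set
$$
\Gamma(F,G) = \sum_{a,b}\langle H^{-1}\nabla F_{ab}, \nabla G_{ab}\rangle, \qquad
\E(F,G) = \int \Gamma(F,G)\, d\nu,
$$
$$
\|F\|_2^2 = \int \|F\|^2 d\nu, \qquad \overline{F} = \int F\, d\nu, \qquad
\Var F = \|F - \overline{F}\|_2^2,
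$$
and we abbreviate $\Gamma(F) = \Gamma(F,F)$, $\E(F) = \E(F,F)$.
The entropy of a bounded matrix function $\rho \ge 0$ (cf. \cite{ChT}) is
$$
\Ent \rho = \int \Tr (\rho\log\rho)\, d\nu - \Tr (\overline{\rho}\log\overline{\rho}).
$$

For a smooth function $f$ on an interval let $f[s,t] = \frac{f(s)-f(t)}{s-t}$ and $f[t,t] = f'(t)$.
In an orthonormal eigenbasis of a symmetric matrix with eigenvalues $\lambda_a$,
the differential of $f$ at this matrix multiplies the $(a,b)$ entry by $f[\lambda_a,\lambda_b]$.
Therefore, at a given point $x$ and in an eigenbasis of $F(x)$,
\begin{equation}
\label{chain}
\Gamma\bigl(f(F),g(F)\bigr) = \sum_{a,b} f[\lambda_a,\lambda_b]\, g[\lambda_a,\lambda_b]\,
\langle H^{-1}\nabla F_{ab}, \nabla F_{ab}\rangle .
\end{equation}

\subsection{The differentiated equation}

Introduce the non-negative matrix
$$
Q_{ij} = \Tr \bigl( H^{-1} (\partial_i H)\, H^{-1} (\partial_j H) \bigr).
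$$
Two differentiations of (\ref{MA}) give the well-known identity
\begin{equation}
\label{LH}
LH = Q + H\, D^2V(T)\, H - D^2U .
\end{equation}
The same three matrices make up the curvature of $L$.

\begin{theorem} {\rm (\cite{Kol14}; see also \cite{KK}).}
\label{ricci}
The Bakry--\'Emery tensor of the metric $H$ with the measure $\nu$ is the quadratic form
with the matrix
$$
R = \tfrac14 Q + \tfrac12 H\, D^2V(T)\, H + \tfrac12 D^2U .
$$
In particular, $R \ge \frac12 D^2U$.
\end{theorem}

We use (\ref{LH}) in the following weak form.

\begin{lemma}
\label{weak}
One has $H \in \mathcal{S}_n$, and every $G \in \mathcal{S}_n$ with $G \ge 0$ satisfies
$$
\E(H,G) + \int \Tr (QG)\, d\nu \le \int \Tr (D^2U\cdot G)\, d\nu .
$$
\end{lemma}
\begin{proof}
Since $V$ is convex, $Q \le LH + D^2U$. Hence
$$
\int \chi_r \Tr Q\, d\nu \le \int \Tr H\cdot L\chi_r\, d\nu + \int \Delta U\, d\nu .
$$
The right-hand side is bounded in $r$ by (\ref{twosided}) and (\ref{cutoff}).
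As $\Tr Q \ge \varepsilon^2\sum_i \|\partial_iH\|^2$, we conclude that $H \in \mathcal{S}_n$.
Now pair the inequality $Q \le LH + D^2U$ with $\chi_r G$, integrate by parts, and let $r\to\infty$.
\end{proof}

\subsection{Dissipation of information}

A positive matrix function $\rho$ has several natural analogs of the Fisher information.
We need two of them, $\E(\rho,\log\rho)$ and $\E(\sqrt{\rho})$.
For a positive definite matrix $\rho$ with eigenvalues $\lambda_a$ and a symmetric matrix $A$,
written in an eigenbasis of $\rho$, set
$$
q_0(\rho,A) = \sum_{a,b} \log[\lambda_a,\lambda_b]\, A_{ab}^2, \qquad
q_1(\rho,A) = \sum_{a,b} \frac{A_{ab}^2}{(\sqrt{\lambda_a}+\sqrt{\lambda_b})^2}.
$$
Thus $q_0$ is the pairing of $A$ with the derivative of $\log\rho$ in the direction $A$,
and $q_1$ is the squared norm of the derivative of $\sqrt\rho$. Both functions are smooth.
The next fact is classical (see \cite{Lieb}, \cite{LR}); we recall its short proof.

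\begin{lemma}
\label{convex}
The functions $q_0$ and $q_1$ are jointly convex in $(\rho,A)$.
\end{lemma}
\begin{proof}
For $t \in [0,1]$ we have
$$
\sum_{a,b}\frac{A_{ab}^2}{t\lambda_a+(1-t)\lambda_b}
= \sup_X \Tr\bigl( 2AX - t\rho XX^T - (1-t)\rho X^TX \bigr),
$$
where $X$ runs over all real matrices. This is a supremum of linear functions of $(\rho,A)$.
It remains to use the formulas
$$
\log[\alpha,\beta] = \int_0^1 \frac{dt}{t\alpha+(1-t)\beta}, \qquad
\frac{1}{(\sqrt\alpha+\sqrt\beta)^2} = \frac{2}{\pi}\int_0^1 \frac{\sqrt{t(1-t)}\, dt}{t\alpha+(1-t)\beta}.
$$
\end{proof}

Part (i) of the following proposition is an instance of the matrix Bakry--\'Emery theorem of
Li, Junge, and LaRacuente \cite{LJL}. Part (ii) plays the role that the stability theorem of
\cite{FIL} plays in \cite{KKos}. In that case the curvature has no useful lower bound by a multiple
of the metric $H$, and the Poincar\'e inequality for the target measure compensates for this.

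\begin{proposition}
\label{dissip}
Let $\rho \in \mathcal{S}_m$, $\rho \ge \delta\, \Id$ for some $\delta>0$, and $\rho_t = P_t\rho$.

{\rm (i)} If $U = \Phi$, then
$$
\Ent\rho \le \E(\rho,\log\rho).
$$

{\rm (ii)} If $\nu = \gamma$, then for every $s \ge 0$
$$
\E(\sqrt{\rho_s}) + \frac{1}{C_P(\mu)}\int_0^s \Var \sqrt{\rho_t}\ dt \le \E(\sqrt\rho).
$$
\end{proposition}
\begin{proof}
Let $q$ be $q_0$ or $q_1$, and let $q(\rho;A,A')$ be the corresponding symmetric bilinear form.
Fix a point $x$. Take a basis at $x$ that is orthonormal for the metric $H$ and extend it
to a local frame $e_1,\dots,e_n$ by parallel transport along the geodesics issuing from $x$.
The Bochner--Weitzenb\"ock formula at $x$ reads
$$
L(e_iu) = e_i(Lu) + \sum_k R(e_i,e_k)\, e_ku .
$$
Put $A_i = e_i\rho_t$ and $j_t = \sum_i q(\rho_t,A_i)$. Then $j_t = \Gamma(\rho_t,\log\rho_t)$ for
$q=q_0$, and $j_t = \Gamma(\sqrt{\rho_t})$ for $q = q_1$. For $t>0$ we have, at the point $x$,
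$$
(L-\partial_t)\rho_t = 0, \qquad (L-\partial_t)A_i = \sum_k R(e_i,e_k)A_k .
$$
Apply the chain rule to $q(\rho_t,A_i)$. The terms containing second derivatives of $q$ are
non-negative by Lemma \ref{convex}. Since the Gram matrix $q(\rho_t;A_i,A_k)$ is non-negative,
Theorem \ref{ricci} gives
\begin{align*}
(L-\partial_t)j_t &\ge 2\sum_{i,k} R(e_i,e_k)\, q(\rho_t;A_i,A_k)
\\
&\ge \sum_{i,k} \langle D^2U e_i,e_k\rangle\, q(\rho_t;A_i,A_k) =: k_t \ge 0.
\end{align*}
The functions $j_t$ and $k_t$ do not depend on the choice of the orthonormal frame.

Multiply this inequality by $\chi_r$ and integrate over $[s_0,s]\times\R^n$, where $s_0>0$.
We have $\rho_t \ge \delta\,\Id$, so that
$\int j_t\, d\nu \le \delta^{-1}\E(\rho_t) \le \delta^{-1}\E(\rho)$.
By (\ref{cutoff}), the term $\iint j_t L\chi_r\, d\nu\, dt$ tends to zero as $r\to\infty$.
Next let $s_0\to0$. Since $\rho_{s_0}\to\rho$ in $W^{1,2}(\nu)$ and the spectra stay in a compact
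subset of $(0,\infty)$, we obtain
\begin{equation}
\label{integrated}
\int j_s\, d\nu + \int_0^s\!\!\int k_t\, d\nu\, dt \le \int j_0\, d\nu .
\end{equation}

If $U=\Phi$, then $k_t = j_t$. Take $q=q_0$. Then $\frac{d}{dt}\Ent\rho_t = -\int j_t\, d\nu$ and
$\Ent\rho_t\to0$ as $t\to\infty$, so (i) follows from (\ref{integrated}).

If $\nu=\gamma$, take $q=q_1$. Since $\sum_i (e_iu)e_i = H^{-1}\nabla u$, we have
$k_t = \sum_u |H^{-1}\nabla u|^2$, where $u$ runs over the entries of $\sqrt{\rho_t}$.
The Poincar\'e inequality for $\mu$ yields
$$
\int |H^{-1}\nabla u|^2 d\gamma = \int |\nabla (u\circ T^{-1})|^2 d\mu
\ge \frac{\Var_\gamma u}{C_P(\mu)} .
$$
Together with (\ref{integrated}) this proves (ii).
\end{proof}

\section{A priori estimates for the Monge--Amp\`ere equation}

From now on $\mu$ is an arbitrary log-concave measure on $\R^n$.
To approximate it, we convolve it with the Gaussian measure of covariance $j^{-1}\Id$,
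multiply the density by $e^{-|x|^2/(2j)}$, normalize, and translate the result so that its
barycenter is that of $\mu$. The measures $\mu_j = e^{-V_j}dx$ obtained in this way have
smooth potentials with
$$
j^{-1}\Id \le D^2V_j \le (j+j^{-1})\Id .
$$
They converge to $\mu$ in variation, and their covariance matrices converge to that of $\mu$.

We shall refer to the following two results.

\begin{theorem} {\rm (\cite{Mil}).}
\label{milman}
For every log-concave measure $\mu$
$$
\sqrt{C_P(\mu)} \le C \sup_f \int \Bigl| f - \int f d\mu \Bigr|\, d\mu,
$$
where $f$ runs over $1$-Lipschitz functions. If $\mu'$ is another log-concave measure and
$\sup_A|\mu(A)-\mu'(A)| \le \frac12$, then $C_P(\mu') \le C\, C_P(\mu)$.
\end{theorem}

\begin{theorem} {\rm (\cite{BKL}).}
\label{KLS}
Every isotropic log-concave measure satisfies $C_P(\mu) \le C$.
\end{theorem}

\subsection{The Poincar\'e constant controls $DT$}

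In this subsection $\nu=\gamma$ and $C_P = C_P(\mu)$. Until Theorem \ref{main} we work under
Assumption I. Fix an orthogonal projection $\Pi$ of rank $m \ge 1$ and regard
$W = \Pi H\Pi$ as an element of $\mathcal{S}_m$. By Lemma \ref{weak},
\begin{equation}
\label{W1}
\E(W,G) \le \int \Tr G\, d\gamma \quad \hbox{for all } G\in\mathcal{S}_m,\ G\ge0 .
\end{equation}
For a unit vector $\theta$, Gaussian integration by parts gives
$$
\int \langle H\theta,\theta\rangle\, d\gamma = \int \langle T,\theta\rangle \langle x,\theta\rangle\, d\gamma
\le \bigl(\Var_\mu \langle \cdot,\theta\rangle\bigr)^{1/2}.
$$
Therefore
\begin{equation}
\label{W2}
\overline{W} \le \sqrt{C_P}\ \Id .
\end{equation}
We are going to estimate the quadratic form
$$
\A(F) = \int \Tr (WF^2)\, d\gamma = \int \|W^{1/2}F\|^2 d\gamma, \quad F\in\mathcal{S}_m .
$$

\begin{lemma}
\label{step}
For every $F\in\mathcal{S}_m$ there exist $F'\in\mathcal{S}_m$ and a constant symmetric matrix $D$ such that
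$$
\|F'\|_2 \le \tfrac12\|F\|_2, \qquad \|D\| \le 2\|F\|_2, \qquad \E(F')\le\E(F),
$$
and
$$
\A(F) \le \A(F'+D) + 16\, C_P \bigl(\E(F)-\E(F')\bigr).
$$
\end{lemma}
\begin{proof}
The case $F=0$ is trivial, so by homogeneity we may assume that $\|F\|_2=1$.
Set $\rho = F^2+\frac3m\Id$ and $\rho_t=P_t\rho$. Then $\int\Tr\rho_t\, d\gamma = 4$ for all $t$.
The function $\lambda\mapsto\sqrt{\lambda^2+3/m}$ is $1$-Lipschitz, so $\E(\sqrt\rho)\le\E(F)$ by (\ref{chain}).

Let $s\ge0$ be the first time at which the continuous function $t \mapsto \Var\sqrt{\rho_t}$ is at most $\frac14$.
By Proposition \ref{dissip}(ii), this time is finite and
\begin{equation}
\label{time}
s \le 4\, C_P\bigl(\E(F)-\E(\sqrt{\rho_s})\bigr).
\end{equation}
On the other hand, (\ref{W1}) shows that
$$
\frac{d}{dt}\int\Tr(W\rho_t)\, d\gamma = -\E(W,\rho_t) \ge -4 .
$$
Hence
\begin{equation}
\label{drift}
\A(F) \le \int\Tr(W\rho)\, d\gamma \le \A(\sqrt{\rho_s})+4s .
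\end{equation}
Let $D$ be the mean of $\sqrt{\rho_s}$ and let $F'=\sqrt{\rho_s}-D$. Then $\|F'\|_2^2\le\frac14$,
$\|D\|^2\le\|\sqrt{\rho_s}\|_2^2=4$, and $\E(F')=\E(\sqrt{\rho_s})$.
The remaining assertions follow from (\ref{time}) and (\ref{drift}).
\end{proof}

\begin{proposition}
\label{form}
Every $F\in\mathcal{S}_m$ satisfies
$$
\sqrt{\A(F)} \le 4\sqrt{C_P\,\E(F)} + 4\, C_P^{1/4}\|F\|_2 .
$$
\end{proposition}
\begin{proof}
Put $F_0=F$ and let $F_{k+1}$, $D_k$ be obtained from $F_k$ by Lemma \ref{step}. Set
$$
b_k = 16\, C_P\bigl(\E(F)-\E(F_k)\bigr)\ge0, \qquad a_k = \sqrt{\A(F_k)+b_k}.
$$
The lemma says that $a_k^2 \le \A(F_{k+1}+D_k)+b_{k+1}$.
Since $\sqrt{\A}$ is a norm, the triangle inequality and (\ref{W2}) give
$$
a_k - a_{k+1} \le \sqrt{\A(D_k)} \le C_P^{1/4}\|D_k\| \le 2^{1-k}C_P^{1/4}\|F\|_2 .
$$
Thus $\sqrt{\A(F)} = a_0 \le a_k+4\,C_P^{1/4}\|F\|_2$ for every $k$.
Finally, $b_k\le16\,C_P\,\E(F)$, and $\A(F_k)\le\varepsilon^{-1}\|F_k\|_2^2\to0$ by (\ref{twosided}).
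\end{proof}

We now close the estimate by taking for $F$ a power of $W$ itself.

\begin{proposition}
\label{proj}
For every $p\ge1$
$$
\Bigl(\frac1m\int\Tr W^p\, d\gamma\Bigr)^{1/p} \le 26\sqrt{p\, C_P}.
$$
\end{proposition}
\begin{proof}
Denote the left-hand side by $a$ and suppose first that $p\ge3$. Let
$$
f(\lambda)=\lambda^{(p-1)/2}, \qquad
g(\lambda)=\frac{(p-1)^2}{4(p-2)}\,\lambda^{p-2}\le\frac p2\,\lambda^{p-2}.
$$
Then $g'=(f')^2$, so $f[\alpha,\beta]^2\le g[\alpha,\beta]$ by the Cauchy inequality.
Take $F=f(W)$. By (\ref{chain}), (\ref{W1}), and the H\"older inequality,
$$
\E(F)\le\E\bigl(W,g(W)\bigr)\le\int\Tr g(W)\, d\gamma\le\frac p2\, m\, a^{p-2}.
$$
Also $\A(F)=ma^p$ and $\|F\|_2^2\le ma^{p-1}$. Proposition \ref{form} gives
$$
a\le\sqrt{8p\,C_P}+4\,C_P^{1/4}\sqrt a\le\sqrt{8p\,C_P}+\frac a2+8\sqrt{C_P}.
$$
Hence $a\le(\sqrt{32p}+16)\sqrt{C_P}\le15\sqrt{p\,C_P}$.
The case $p<3$ follows from the case $p=3$, because $15\sqrt3<26$.
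\end{proof}

It remains to replace $\Pi$ by an arbitrary non-negative matrix and to remove Assumption I.
This leads to our main estimate, in which the dimension does not appear.

\begin{theorem}
\label{main}
Let $\mu$ be a log-concave measure on $\R^n$ and let $T$ be the optimal transportation of
$\gamma$ onto $\mu$. Then for every $p\ge1$ one has $T\in W^{1,p}_{loc}$, and for every
symmetric matrix $B\ge0$
$$
\int\Tr (B\cdot DT)^p\, d\gamma \le \bigl(C\, p\, C_P(\mu)\bigr)^{p/2}\, \Tr B^p .
$$
\end{theorem}
\begin{proof}
Suppose first that Assumption I holds. We use the Marcinkiewicz interpolation argument.
Let $\Pi_r$ be the spectral projection of $B$ corresponding to $(r,\infty)$ and let $N(r)$ be its rank.
Then
$$
B=\int_0^\infty\Pi_r\, dr, \qquad \Tr B^p=\int_0^\infty pu^{p-1}N(u)\, du .
$$
Put $K=26\sqrt{2p\,C_P}$ and
$$
X=H^{1/2}BH^{1/2}, \qquad X_u=\int_0^uH^{1/2}\,\Pi_rH^{1/2}dr .
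$$
By Proposition \ref{proj} and the triangle inequality,
$$
\Bigl(\int\Tr X_u^{2p}\, d\gamma\Bigr)^{1/(2p)}\le Ku\int_0^1N(su)^{1/(2p)}ds .
$$
Let $n_X(t)$ be the number of eigenvalues of $X$ exceeding $t$.
The rank of $X-X_u$ is at most $N(u)$, so $n_X(t) \le N(u) + t^{-2p}\Tr X_u^{2p}$. Hence
$$
\int n_X(Ku)\, d\gamma\le N(u)+\Bigl(\int_0^1N(su)^{1/(2p)}ds\Bigr)^{2p}.
$$
Integrate this against $pu^{p-1}du$. By the Minkowski inequality, the last term contributes at most
$\bigl(\int_0^1s^{-1/2}ds\bigr)^{2p}\Tr B^p$. We obtain
$$
\int\Tr X^p\, d\gamma\le K^p(1+4^p)\Tr B^p\le(5K)^p\,\Tr B^p .
$$

In the general case let $\nabla\Phi_j$ be the optimal transportation of $\gamma$ onto $\mu_j$,
with $\Phi_j(0)=0$. By Theorem \ref{milman}, $C_P(\mu_j)\le C\,C_P(\mu)$ for large $j$.
The integrals $\int|\nabla\Phi_j|^2d\gamma$ are bounded, so a subsequence of the convex functions
$\Phi_j$ converges locally uniformly, and their gradients converge almost everywhere.
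The gradient of the limit takes $\gamma$ to $\mu$, hence it equals $T$ by uniqueness.
By the estimate already proved, the matrices $D^2\Phi_j$ are bounded in $L^q(\gamma)$ for every
finite $q$. Thus they converge weakly in these spaces to $DT$. The left-hand side of the
required inequality is convex in $DT$, hence weakly lower semicontinuous, and the theorem follows.
\end{proof}

\subsection{Covariance controls the K\"ahler--Einstein potential}

Here we add the following condition.

\medskip
{\bf Assumption II.} The log-concave measure $\mu$ has zero mean.
\medskip

By the main theorem of \cite{CK}, $\mu$ is then the moment measure of a convex function
$\Phi\colon\R^n\to\R\cup\{+\infty\}$ that is essentially continuous: it is lower semicontinuous
and its discontinuity points form a set of $(n-1)$-dimensional Hausdorff measure zero.
Such a function is unique up to a translation, and we always mean this $\Phi$.
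We put $\nu=e^{-\Phi}dx$ and denote by $\Sigma$ the covariance matrix of $\mu$.

First we check that Section 2 applies. The upper bound in the next lemma is known
(see \cite{Kl14}, \cite{Fa}), and a proof of the lower bound is sketched in \cite{KKos}.
We include an argument that gives both.

\begin{lemma}
\label{regular}
If $V$ is smooth and $\varepsilon\,\Id\le D^2V\le\varepsilon^{-1}\Id$, then $\Phi$ is smooth and
$\varepsilon\,\Id\le D^2\Phi\le\varepsilon^{-1}\Id$.
\end{lemma}
\begin{proof}
Let $\mathcal K$ be the set of functions $U$ with $U(0)=0$, $\nabla U(0)=0$, and
$\varepsilon\,\Id\le D^2U\le\varepsilon^{-1}\Id$ in the sense of distributions.
It is convex and compact in $C^1_{loc}$.
For $U\in\mathcal K$ let $\nabla\varphi$ be the optimal transportation of the normalized measure
$e^{-U}dx$ onto $\mu$. The Hessian of $\varphi$ satisfies (\ref{twosided}).
If $x_0$ is the minimum point of $\varphi$, then $\varphi(\cdot+x_0)-\varphi(x_0)\in\mathcal K$.
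This self-mapping of $\mathcal K$ is continuous, by compactness and the uniqueness of the optimal
transportation. By the Schauder--Tychonoff theorem it has a fixed point $U$.

For this $U$ we have $\nabla\varphi(x)=\nabla U(x-x_0)$. Since $\mu$ has zero mean and
$\int\nabla U\, e^{-U}dx=0$,
$$
0=\int\langle\nabla U(x)-\nabla U(x-x_0),x_0\rangle\, e^{-U}dx\ge\varepsilon|x_0|^2\int e^{-U}dx .
$$
Hence $x_0=0$, and $\Phi$ coincides with $U$ up to a translation and an additive constant.
Smoothness follows from (\ref{KE}) by \cite{Caf90} and the Schauder estimates.
\end{proof}

\begin{lemma}
\label{entropy}
Let $V$ be as in Lemma {\rm\ref{regular}}. For a symmetric matrix $B\ge0$ set $H_B=B^{1/2}HB^{1/2}$.
Then for every $p\ge1$
$$
\Ent H_B^p\le p\int\Tr H_B^p\, d\nu .
$$
\end{lemma}
\begin{proof}
By continuity we may assume that $B$ is invertible. The function
$\Phi(B^{1/2}x)-\frac12\log\det B$ has the Hessian $H_B(B^{1/2}x)$, and its moment measure is the image
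of $\mu$ under $B^{1/2}$. This image satisfies our assumptions with another $\varepsilon$.
So it suffices to treat $B=\Id$.

Lemma \ref{weak} with $U=\Phi$ and $G=H^{p-1}$ gives
\begin{equation}
\label{energy}
\int\Bigl(\Gamma(H,H^{p-1})+\Tr(QH^{p-1})\Bigr)d\nu\le\int\Tr H^p\, d\nu .
\end{equation}
At a given point, choose orthonormal coordinates in which $H$ is diagonal with eigenvalues $\lambda_a$,
and denote the third derivatives of $\Phi$ by $\Phi_{abc}$. Then
$\Tr(QH^{p-1})=\sum\lambda_a^{p-1}\Phi_{abc}^2/(\lambda_b\lambda_c)$.
After symmetrization in $a$ and $b$, the integrand on the left of (\ref{energy}) becomes
$$
\sum_{a,b,c}\frac{\Phi_{abc}^2}{\lambda_c}
\Bigl(\frac{\lambda_a^{p-1}-\lambda_b^{p-1}}{\lambda_a-\lambda_b}
+\frac{\lambda_a^p+\lambda_b^p}{2\lambda_a\lambda_b}\Bigr)
=\sum_{a,b,c}\frac{\Phi_{abc}^2}{\lambda_c}\cdot
\frac{\lambda_a^p-\lambda_b^p}{\lambda_a-\lambda_b}\cdot
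\frac{\lambda_a+\lambda_b}{2\lambda_a\lambda_b}.
$$
The convexity of $1/\lambda$ implies that
$\log[\lambda_a,\lambda_b]\le\frac{\lambda_a+\lambda_b}{2\lambda_a\lambda_b}$.
By (\ref{chain}), the last sum is therefore at least $\Gamma(H^p,\log H)$. Thus
$\E(H^p,\log H^p)\le p\int\Tr H^p\, d\nu$, and we conclude by Proposition \ref{dissip}(i).
\end{proof}

For scalar functions, such an entropy bound can be integrated in $p$ by the Herbst argument.
For matrices the obstacle is the unknown mean of $H_B^p$, which enters the entropy.
We remove it by optimizing over $B$. A related device is used for completely bounded
Schatten norms in quantum information theory (see \cite{BeK}).

\begin{theorem}
\label{main-KE}
Let $\mu$ be a centered log-concave measure with covariance $\Sigma$, and let $\mu$ be
the moment measure of $\Phi$. Then for every $p\ge1$ the function $\Phi$ belongs to $W^{2,p}_{loc}$
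in the interior of its domain, and for every symmetric matrix $B\ge0$
$$
\int\Tr(B\cdot D^2\Phi)^p\, e^{-\Phi}dx\le p^p\,\Tr(B\Sigma)^p .
$$
\end{theorem}
\begin{proof}
Let first $V$ be as in Lemma \ref{regular}. After a linear change of variables we may assume that
$\Sigma=\Id$. Integration by parts gives
$\overline H=\int\nabla\Phi\otimes\nabla\Phi\, d\nu=\Id$. Set
$$
\psi_B(p)=\frac1p\log\frac{\int\Tr H_B^p\, d\nu}{\Tr B^p}, \qquad
\psi(p)=\max_{B\ge0,\ B\ne0}\psi_B(p).
$$
By homogeneity and compactness, the maximum is attained and $\psi$ is continuous on $[1,\infty)$.
Also $\psi(1)=0$. We have to show that $\psi(p)\le\log p$.

Fix $p>1$ and a maximizer $B$ with $\Tr B^p=1$, and put $M=\int\Tr H_B^p\, d\nu$.
For a symmetric matrix $S$ let $B_t=B^{1/2}e^{tS}B^{1/2}$. Then
$$
\Tr H_{B_t}^p=\Tr\bigl(e^{tS/2}H_Be^{tS/2}\bigr)^p, \qquad
\Tr B_t^p=\Tr\bigl(e^{tS/2}Be^{tS/2}\bigr)^p .
$$
The derivatives of these functions at $t=0$ are $p\Tr(SH_B^p)$ and $p\Tr(SB^p)$.
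This holds for singular $B$ as well, because $p>1$. Since $S$ is arbitrary, maximality implies
$$
\int H_B^p\, d\nu=MB^p .
$$
Using this identity and Lemma \ref{entropy}, we find
$$
p^2\psi_B'(p)=\frac1M\int\Tr\bigl(H_B^p\log H_B^p\bigr)d\nu-\Tr(B^p\log B^p)-\log M
=\frac{\Ent H_B^p}{M}\le p .
$$
As $\psi\ge\psi_B$ with equality at $p$, it follows that
$$
\limsup_{q\uparrow p}\frac{\psi(p)-\psi(q)}{p-q}\le\psi_B'(p)\le\frac1p .
$$
Hence the continuous function $\psi(p)-\log p$ is non-increasing, as required.

In the general case, let $\mu_j$ be the moment measure of $\Phi_j$, where $f_j=e^{-\Phi_j}$
has zero mean. We use standard facts on log-concave densities (see \cite{BGVV}, \cite{CS}).
An isotropic log-concave density satisfies
$$
c_n{\bf 1}_{\{|x|\le c_n\}}\le f\le C_ne^{-c_n|x|}
$$
with constants depending only on $n$. For a smooth log-concave density $f$ and a unit vector $\theta$,
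the integral $\int|\partial_\theta f|\,dx$ equals $2\int_{\theta^\perp}\sup_tf(z+t\theta)\,dz$.
Consequently, if $S_j$ is the covariance matrix of $f_j$, then $|S_j^{-1/2}\theta|$ is comparable,
up to constants depending on $n$, with
$$
\int|\partial_\theta f_j|\, dx=\int|\langle y,\theta\rangle|\, d\mu_j(y).
$$
So the matrices $S_j$ and $S_j^{-1}$ are bounded. Along a subsequence, $f_j$ converges to a
log-concave density $f=e^{-\Psi}$ in $L^1$, and locally uniformly in the interior $\Omega$ of its support.
We take $\Psi$ lower semicontinuous. Then $\nabla\Phi_j\to\nabla\Psi$ almost everywhere in $\Omega$,
so $\mu$ is the moment measure of $\Psi$.

The integrals $4\int|\nabla\sqrt{f_j}|^2dx=\int|y|^2d\mu_j$ are bounded.
Hence $\sqrt f\in W^{1,2}(\R^n)$ and $f\in W^{1,1}(\R^n)$. Therefore $f$ vanishes almost everywhere on
$\partial\Omega$ with respect to the surface measure, i.e., $\Psi$ is essentially continuous.
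By uniqueness, $\Psi$ is a translate of $\Phi$.
On every compact subset of $\Omega$ the weights $f_j$ converge uniformly to a positive limit,
and the matrices $D^2\Phi_j$ are bounded in $L^q$ for all finite $q$.
We conclude by weak lower semicontinuity, as in Theorem \ref{main}, and exhaust $\Omega$ by compact sets.
\end{proof}

\begin{remark}
\rm
For $p=2$ the arguments of \cite{ChK} and \cite{Let} give this inequality with the sharp constant $2$
in place of $4$. We do not know the best constant for general $p$.
By Remark \ref{sharp} below, it is at least $(p/e)^p$.
\end{remark}

\subsection{Operator norms and exponential moments}

We now deduce the statements of the introduction.

\begin{corollary}
\label{cor-gauss}
In the setting of Theorem {\rm\ref{main}},
$$
\int\Tr\exp\Bigl(\frac{c\,(DT)^2}{C_P}\Bigr)d\gamma\le2n,
\qquad
c\sqrt{C_P}\le\int\|DT\|_{op}\, d\gamma\le C\sqrt{C_P\log(en)} .
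$$
If $\mu$ is isotropic, then for all $p\ge1$
$$
\Bigl(\int\|DT\|_{op}^p\, d\gamma\Bigr)^{1/p}\le C\sqrt{p+\log n}.
$$
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} with $B=\Id$. The first inequality follows by expanding the exponential
and using $k^k\le e^kk!$. For $q=p+\log n$ we have $n^{1/q}\le e$, so
$$
\Bigl(\int\|DT\|_{op}^p\, d\gamma\Bigr)^{1/p}\le\Bigl(\int\Tr(DT)^q\, d\gamma\Bigr)^{1/q}
\le C\sqrt{q\,C_P}.
$$
This gives the other upper bounds; in the isotropic case we use Theorem \ref{KLS}.
For a $1$-Lipschitz function $f$, the Gaussian $L^1$-Poincar\'e inequality applied to $f\circ T$ yields
$\int|f-\int fd\mu|\, d\mu\le C\int\|DT\|_{op}\, d\gamma$.
The lower bound now follows from Theorem \ref{milman}.
\end{proof}

\begin{corollary}
\label{cor-KE}
Let an isotropic log-concave measure be the moment measure of $\Phi$. Then for $0\le\lambda<1/e$
$$
\int\Tr\exp(\lambda D^2\Phi)\, e^{-\Phi}dx\le\frac{n}{1-e\lambda},
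\qquad
\int\|D^2\Phi\|_{op}\, e^{-\Phi}dx\le e\log(en).
$$
\end{corollary}
\begin{proof}
Apply Theorem \ref{main-KE} with $B=\Id$. For the first inequality sum over integer $p$,
and for the second take $p=\log(en)$.
\end{proof}

\begin{remark}
\label{sharp}
\rm
{\bf (Sharpness).} Let $\mu$ be the law of $(\xi_1-1,\dots,\xi_n-1)$, where the $\xi_i$ are independent
standard exponential variables. This measure is isotropic and log-concave, and $C_P(\mu)=4$.
The optimal transportation of $\gamma$ onto $\mu$ acts coordinatewise, and
$$
\partial_iT_i(x)=\frac{e^{-x_i^2/2}}{\int_{x_i}^\infty e^{-t^2/2}dt}\ge \max(x_i,0) .
$$
Hence $\int\|DT\|_{op}\, d\gamma\ge c\sqrt{\log(en)}$, and the growth in $p$ in Theorem \ref{main}
is optimal. This completes the proof of Theorem \ref{intro1}.

The same $\mu$ is the moment measure of $\Phi(x)=\sum_i(e^{x_i}-x_i)$. Under $e^{-\Phi}dx$
the eigenvalues $e^{x_i}$ of $D^2\Phi$ are independent standard exponential variables. Thus
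$$
\int\Tr(D^2\Phi)^pe^{-\Phi}dx=n\int_0^\infty t^pe^{-t}dt\ge n\Bigl(\frac pe\Bigr)^p,
\qquad
\int\|D^2\Phi\|_{op}\, e^{-\Phi}dx=\sum_{k=1}^n\frac1k .
$$
\end{remark}

\begin{remark}
\rm
A logarithmic bound for (\ref{mean}) does not require Theorem \ref{KLS}.
As in \cite{KKos}, the Brascamp--Lieb inequality for $e^{-\Phi_j}dx$ shows that
$\Var_{\mu_j}f\le\int\|D^2\Phi_j\|_{op}\, e^{-\Phi_j}dx$ for every $1$-Lipschitz $f$.
Theorems \ref{main-KE} and \ref{milman} then give $C_P(\mu)\le C\log(en)$ for isotropic $\mu$,
which is the bound of Klartag \cite{Kl23}. Substituting it into Corollary \ref{cor-gauss}, we get
$\int\|DT\|_{op}\, d\gamma\le C\log(en)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BGL}
D.~Bakry, I.~Gentil, M.~Ledoux,
{\it Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{BeK}
S.~Beigi, C.~King,
Hypercontractivity and the logarithmic Sobolev inequality for the completely bounded norm,
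J. Math. Phys. 57 (2016), 015206.

\bibitem{BKL}
P.~Bizeul, B.~Klartag, J.~Lehec,
Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture, arXiv:2610.05474.

\bibitem{BGVV}
S.~Brazitikos, A.~Giannopoulos, P.~Valettas, B.-H.~Vritsiou,
{\it Geometry of isotropic convex bodies}, Amer. Math. Soc., 2014.

\bibitem{Caf90}
L.A.~Caffarelli,
Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation,
Ann. of Math. 131 (1990), 135--150.

\bibitem{Caf00}
L.A.~Caffarelli,
Monotonicity properties of optimal transportation and the FKG and related inequalities,
Comm. Math. Phys. 214 (2000), 547--563.

\bibitem{ChT}
R.Y.~Chen, J.A.~Tropp,
Subadditivity of matrix $\varphi$-entropy and concentration of random matrices,
Electron. J. Probab. 19 (2014), no. 27.

\bibitem{ChK}
Y.~Chen, B.~Klartag,
Digesting the proof of the sharp thin-shell inequality, arXiv:2607.23307.

\bibitem{CK}
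D.~Cordero-Erausquin, B.~Klartag,
Moment measures, J. Funct. Anal. 268 (2015), 3834--3866.

\bibitem{CS}
M.~Cule, R.~Samworth,
Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density,
Electron. J. Stat. 4 (2010), 254--270.

\bibitem{Fa}
M.~Fathi,
Stein kernels and moment maps, Ann. Probab. 47 (2019), 2172--2185.

\bibitem{FIL}
M.~Fathi, E.~Indrei, M.~Ledoux,
Quantitative logarithmic Sobolev inequalities and stability estimates,
Discrete Contin. Dyn. Syst. 36 (2016), 6835--6853.

\bibitem{Kl14}
B.~Klartag,
Logarithmically-concave moment measures I,
in: Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2116, Springer, 2014, 231--260.

\bibitem{Kl23}
B.~Klartag,
Logarithmic bounds for isoperimetry and slices of convex sets,
Ars Inven. Anal. (2023), Paper No. 4.

\bibitem{KK}
B.~Klartag, A.V.~Kolesnikov,
Eigenvalue distribution of optimal transportation, Anal. PDE 8 (2015), 33--55.

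\bibitem{Kol11}
A.V.~Kolesnikov,
Mass transportation and contractions, arXiv:1103.1479.

\bibitem{Kol13}
A.V.~Kolesnikov,
On Sobolev regularity of mass transport and transportation inequalities,
Theory Probab. Appl. 57 (2013), 243--264.

\bibitem{Kol14}
A.V.~Kolesnikov,
Hessian metrics, $CD(K,N)$-spaces, and optimal transportation of log-concave measures,
Discrete Contin. Dyn. Syst. 34 (2014), 1511--1532.

\bibitem{KKos}
A.V.~Kolesnikov, E.D.~Kosov,
Moment measures and stability for Gaussian inequalities, arXiv preprint, January 2018.

\bibitem{LR}
A.~Lesniewski, M.B.~Ruskai,
Monotone Riemannian metrics and relative entropy on noncommutative probability spaces,
J. Math. Phys. 40 (1999), 5702--5724.

\bibitem{Let}
B.~Letwin,
The KLS constant is $O(\log^{1/4}n)$, arXiv:2607.24164.

\bibitem{LJL}
H.~Li, M.~Junge, N.~LaRacuente,
Graph H\"ormander systems, arXiv:2006.14578.

\bibitem{Lieb}
E.H.~Lieb,
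Convex trace functions and the Wigner--Yanase--Dyson conjecture,
Adv. Math. 11 (1973), 267--288.

\bibitem{MS}
D.~Mikulincer, Y.~Shenfeld,
The Brownian transport map, Probab. Theory Related Fields 190 (2024), 379--444.

\bibitem{Mil}
E.~Milman,
On the role of convexity in isoperimetry, spectral gap and concentration,
Invent. Math. 177 (2009), 1--43.

\end{thebibliography}

\end{document}
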